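\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Isom}{\operatorname{Isom}}
\newtheorem{MThm}{Theorem}
\renewcommand{\theMThm}{\Alph{MThm}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Growth, amenability and the large scale geometry of CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group which embeds quasi-isometrically in a finite dimensional CAT(0) space is virtually abelian or has exponential growth. In particular, no group of intermediate growth embeds quasi-isometrically in a Hadamard manifold, a Euclidean building or a finite product of trees. We also prove that an amenable group which is quasi-isometric to a CAT(0) space is virtually abelian. The group is not assumed to act on the space. The main technical step shows that a Lipschitz map from an amenable group to a CAT(0) space of finite rank can be moved a bounded distance so that it looks Euclidean, up to bounded error, on most balls of any given radius.
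\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the restrictions that nonpositive curvature places on a group when the curvature is visible only at large scale. Let $G$ be a finitely generated group with word length $|\cdot|$. A map $f$ from $G$ to a metric space $X$ is a \emph{quasi-isometric embedding} if there are constants $c,C,L>0$ with
\begin{equation}\label{qi}
c\,|x^{-1}y|-C\le d(f(x),f(y))\le L\,|x^{-1}y|\qquad(x,y\in G).
\end{equation}
Pauls \cite{Pa} proved that a nonabelian simply connected nilpotent Lie group has no quasi-isometric embedding in a CAT(0) space. By Gromov's polynomial growth theorem, a group of polynomial growth which has such an embedding is therefore virtually abelian. Our two main results treat all groups of subexponential growth and all amenable groups, for which no structure theory is available.

\begin{MThm}\label{A}
A finitely generated group which embeds quasi-isometrically in a CAT(0) space of finite rank is virtually abelian or has exponential growth.
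\end{MThm}

\begin{MThm}\label{B}
A finitely generated amenable group which is quasi-isometric to a CAT(0) space is virtually abelian.
\end{MThm}

Here $X$ has \emph{rank at most $n$} if no ultralimit of pointed copies of $X$ contains an isometric copy of $\R^{n+1}$. Every finite dimensional CAT(0) space has finite rank, as does every finite product of CAT($-1$) spaces. Neither local compactness nor bounded geometry is required. Thus a group of intermediate growth has no quasi-isometric embedding in a Hadamard manifold, a Euclidean building, a finite dimensional CAT(0) cube complex or a finite product of trees. By \cite{Hu} it has none in a mapping class group either.

In Theorem \ref{A}, subexponential growth cannot be relaxed to amenability: the lamplighter group $(\Z/2)\wr\Z$ embeds quasi-isometrically in a product of two trees. For amenable groups the proof gives the following instead.

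\begin{MThm}\label{C}
An infinite finitely generated amenable group which embeds quasi-isometrically in a CAT(0) space of finite rank has a subgroup of finite index which surjects onto $\Z$.
\end{MThm}

For isometric actions, statements of this kind are well known. Adams and Ballmann \cite{AB}, following work of Avez, Zimmer, and Burger and Schroeder on manifolds, showed that an amenable group acting properly and cocompactly on a CAT(0) space is virtually abelian. Caprace and Monod \cite{CM} showed that a discrete isometry group of a proper cocompact CAT(0) space cannot have intermediate growth. Izeki \cite{Iz} and Izeki and Karlsson \cite{IK} found invariant flats and fixed points for actions of Liouville groups on finite dimensional CAT(0) spaces. Theorems \ref{B} and \ref{A} are large scale counterparts of the first two of these results.

Less is known without an action. Cornulier \cite{Co} used the theorem of Pauls to determine the connected Lie groups which embed quasi-isometrically in CAT(0) spaces, and Li \cite{Li} made that theorem quantitative. These arguments rest on differentiation in Carnot groups. Erschler and Mitrofanov \cite{EM} proved that amenable groups of finite Assouad--Nagata dimension have Shalom's property $H_{\mathrm{FD}}$, which gives Theorem \ref{C} when the target has finite Assouad--Nagata dimension. They also note that, conjecturally, a group of finite Assouad--Nagata dimension has polynomial or exponential growth. Theorem \ref{A} proves this dichotomy for the groups which embed quasi-isometrically in a finite product of trees. To our knowledge even that case is new.

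We are not able to remove the rank hypothesis from Theorem \ref{A}, although Pauls needs no such hypothesis in the case of polynomial growth. Removing it would prove, for groups of subexponential growth, the conjecture of Cornulier, Tessera and Valette \cite{CTV} that only virtually abelian groups embed quasi-isometrically in Hilbert space.

We now outline the argument. Averaging with an invariant mean, an idea of Gromov (see \cite{CTV}), turns $f$ into an isometric action of $G$ on a CAT(0) space $Y$ of maps $G\to X$. The space $Y$ has infinite rank in general, so the theorems on actions quoted above do not apply to it. We proceed in three steps.

The first step takes the place of differentiation. We push $f$ repeatedly towards distant points, each time splitting off one more Euclidean direction. In the limit we obtain a stationary random Lipschitz map $\Phi:G\to\R^n$ (Theorem \ref{flat}). Successive splittings are familiar from the study of amenable isometry groups and equivalence relations \cite{AB,CL,AH}. Here they are carried out tile by tile on a tiling of $G$.

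The second step shows that $\Phi$ is sublinearly close to a homomorphism $\chi$ on a subgroup of finite index. As in the work of Shalom \cite{Sh}, the obstacle is a weakly mixing harmonic cocycle. From such a cocycle we build a Markov chain on $G$ which has positive speed, but along which an independent copy of $\Phi$ has no drift. This is incompatible with \eqref{qi}.

The limit in the first step may forget much of the geometry of $G$. For the lamplighter group it forgets the lamps. The third step shows that nothing is lost when the growth is subexponential (Theorem \ref{action}). Random walks with drift provide a fixed point at infinity of $Y$ for every Euclidean direction. Flowing towards these points straightens an arbitrary path in $G$, and it follows that $\chi$ has finite kernel.

Sections \ref{amen} and \ref{cat} collect what we need about amenable groups and CAT(0) spaces. Sections \ref{secflat}, \ref{seccocycle} and \ref{secaction} contain the three steps. In Section \ref{end} we deduce the main theorems.

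\section{Amenable groups}\label{amen}

Throughout, $G$ is an infinite amenable group with a finite symmetric generating set $S$, and $B_r=\{g:|g|\le r\}$. Groups of subexponential growth are amenable. A function on $G$ is $o(|g|)$ if, for each $\eps>0$, its absolute value is at most $\eps|g|$ plus a constant.

Fix a right invariant mean $m$ on $\ell^\infty(G)$. We write $m_x\phi(x)$ for the mean of $\phi$, and $m(A)$ for the mean of the indicator function of $A$. If $\phi$ is a bounded function on $G\times G$ which vanishes when $|x^{-1}y|$ is large, then invariance gives
\[
m_x\sum_y\phi(x,y)=m_y\sum_x\phi(x,y).
\]
We use two consequences. A bijection $A\to A'$ of bounded displacement forces $m(A)=m(A')$. Also, if $G$ is partitioned into sets $T$ of uniformly bounded diameter, and $|A\cap T|\le\eps|T|$ for each of them, then $m(A)\le\eps$.

\begin{Thm}[Downarowicz--Huczek--Zhang \cite{DHZ}]
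For all $r,\eps>0$ there is a partition of $G$ into left translates of finitely many finite sets, such that in each tile $T$ at least $(1-\eps)|T|$ points $x$ satisfy $xB_r\subset T$.
\end{Thm}

We call such a partition an \emph{$(r,\eps)$-tiling}.

The \emph{law} of a map $\omega$ from $G$ to a compact metric space is the Borel probability measure $\phi\mapsto m(\phi\circ\omega)$. If the laws of maps $\omega_i$ converge weakly to $\nu$, then
\begin{equation}\label{port}
\liminf_i m\{x:\omega_i(x)\in U\}\ge\nu(U)\quad\text{for every open set }U.
\end{equation}

Subexponential growth enters only through the next two statements.

\begin{Thm}[Avez \cite{Av}; see also \cite{KV}]\label{avez}
Let $G$ have subexponential growth, and let $\mu$ be a probability measure with support $S$, not necessarily symmetric. Then every bounded $\mu$-harmonic function on $G$ is constant.
\end{Thm}

A \emph{cocycle} for an orthogonal representation $\pi$ of $G$ on $V$ is a map $\Psi:G\to V$ with $\Psi(gh)=\Psi(g)+\pi(g)\Psi(h)$. It is the orbit of $0$ under an action by affine isometries, and $\|\Psi(g)\|\le|g|\max_{s\in S}\|\Psi(s)\|$. On a subgroup $G'$, the projection of $\Psi$ to the space $V^{G'}$ of $G'$-invariant vectors is a homomorphism.

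\begin{Lem}\label{fd}
Let $G$ have subexponential growth and let $\dim V<\infty$. There is a subgroup $G_V$ of finite index such that, on every subgroup $G'\subset G_V$, the cocycle $\Psi$ is at bounded distance from its projection to $V^{G'}$.
\end{Lem}

\begin{proof}
The image of $G$ in $\Isom(V)$ is a finitely generated linear group of subexponential growth, so it is virtually nilpotent \cite{Ti,Mi,Wo}. Choose $G_V$ with nilpotent image. It suffices to show that the affine action of $G'$ on $(V^{G'})^\perp$ has a fixed point. Let $A$ be a minimal invariant affine subspace. If $G'$ acts nontrivially on $A$, its image in $\Isom(A)$ has a central element $z\ne1$. The points of minimal displacement of $z$ form an invariant affine subspace, so $z$ is a translation of $A$. Its translation vector is nonzero and $G'$-invariant, which is impossible.
\end{proof}

\section{CAT(0) spaces}\label{cat}

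We refer to \cite{BH} for the basic theory. Passing to completions, we assume that all CAT(0) spaces are complete. If an ultralimit of $X$ contains $\R^{k}$, then so does an asymptotic cone of $X$. Hence spaces of finite dimension, or of finite telescopic dimension, have finite rank \cite[\S2.1]{CL}.

We use three standard facts. Along a unit speed geodesic $\gamma$, the function $d(\gamma(t),z)^2-t^2$ is convex. In a quadrilateral, the sum of the squares of the diagonals is at most the sum of the squares of the sides. Finally, the union of the flats parallel to a given $k$-flat is convex and splits as $\R^k\times Z'$, the flats being the sets $\R^k\times\{z\}$ \cite[\S2.3]{KL}.

\subsection{Busemann flows}
Let $z,z'$ be at distances $D,D'\ge t$ from a point $p$, and let $z_t,z'_t$ be obtained by moving them a distance $t$ towards $p$. Triangle comparison gives $d(z_t,z'_t)\le d(z,z')$ and
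\[
d(z_t,z')^2\le d(z,z')^2+t^2-t(D-D')\frac{D+D'}{D}.
\]
We let $p$ tend to infinity in one of two ways: along a ray in a fixed space $Z$, or along a sequence of points in spaces with ultralimit $Z$. In both cases the normalized distance from $p$ converges to a convex $1$-Lipschitz function $b$ on $Z$. The motion towards $p$ converges to a semigroup of $1$-Lipschitz maps $R_t$, $t\ge0$, whose trajectories are unit speed rays. We have $b(R_tz)=b(z)-t$ and
\begin{equation}\label{bus}
d(R_tz,z')^2\le d(z,z')^2+t^2-2t\bigl(b(z)-b(z')\bigr).
\end{equation}
We call $(b,R)$ a \emph{Busemann flow}.

\begin{Lem}\label{rays}
Let $\gamma,\gamma'$ be trajectories of a Busemann flow, parametrized for $s\ge s_0$ so that $b(\gamma(s))=b(\gamma'(s))=-s$. Then $\delta(s)=d(\gamma(s),\gamma'(s))$ is nonincreasing, and
\[
\delta(s')^2\le d(\gamma(s),\gamma'(s'))^2-(s'-s)^2\le\delta(s)^2\qquad(s_0\le s\le s').
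\]
\end{Lem}

\begin{proof}
Monotonicity holds because $R_t$ is $1$-Lipschitz. The upper bound is \eqref{bus} with $z=\gamma'(s)$ and $z'=\gamma(s)$. For the lower bound, fix $s'$. The function $\tau\mapsto d(\gamma(\tau),\gamma'(s'))^2-(\tau-s')^2$ is convex. By the upper bound, with the two rays exchanged, it is at most $\delta(s')^2$ for $\tau\ge s'$. It is therefore nonincreasing, and its value at $s'$ is $\delta(s')^2$.
\end{proof}

\begin{Lem}\label{flats}
Suppose $b$ is constant on a flat $E$. Then $R_t$ maps $E$ isometrically onto a parallel flat, and $d(R_tz,z')^2=d(z,z')^2+t^2$ for $z,z'\in E$.
\end{Lem}

\begin{proof}
The function $z'\mapsto d(R_tz,z')^2-d(z,z')^2$ is convex on $E$. It is at most $t^2$ by \eqref{bus}, so it is constant, and it equals $t^2$ at $z$. The quadrilateral inequality for $z,z',R_tz',R_tz$ now gives $d(R_tz,R_tz')\ge d(z,z')$. The reverse inequality always holds.
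\end{proof}

\subsection{Isometric actions}\label{actions}
When $G$ acts by isometries on $Y$, we put $\ell_y(g)=d(y,gy)$. This function is subadditive, and $|\ell_y-\ell_{y'}|\le2d(y,y')$. Let $s_1,s_2,\dots$ be a stationary random sequence in a finite subset of $G$, and let $w_N=s_1\cdots s_N$. By subadditivity, the \emph{speed}
\begin{equation}\label{speed}
\lim_{N\to\infty}\frac{\mathbb E\,\ell_y(w_N)}N=\inf_N\frac{\mathbb E\,\ell_y(w_N)}N
\end{equation}
exists. It does not depend on $y$.

\begin{Thm}[Karlsson--Margulis \cite{KM}]\label{km}
Suppose that $Y$ is CAT(0), that the $s_j$ are independent, and that the speed $\alpha$ is positive. Then almost surely there is a unique ray $\gamma$ from $y$ with $d(w_Ny,\gamma(\alpha N))=o(N)$.
\end{Thm}

Now let $f:G\to X$ be a Lipschitz map to a CAT(0) space. On the set of maps $u:G\to X$ at bounded distance from $f$, define a pseudometric by
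\[
d(u,u')^2=m_x\,d(u(x),u'(x))^2 .
\]
Pointwise midpoints satisfy the CAT(0) midpoint inequality, so the completion $Y_f$ of the associated metric space is CAT(0). The formula $(gu)(x)=u(xg)$ defines an isometric action of $G$ on $Y_f$, with
\[
\ell_u(g)^2=m_x\,d(u(x),u(xg))^2 .
\]
If $f$ satisfies \eqref{qi}, then $\ell_f(g)\ge c|g|-C$.

\section{Flat limits of Lipschitz maps}\label{secflat}

\subsection{Definitions and a preliminary lemma}
The following definition says that the image of a finite set lies, approximately, in a large piece of a product with a factor $\R^k$.

\begin{Def}
Let $P\subset G$ be finite and let $q\ge1$. A \emph{$(k,q)$-splitting} of a map $u:P\to X$ consists of a map $\Phi:P\to\R^k$, a pseudometric $\rho$ on $P$, and points $F(x,a)\in X$ for $x\in P$ and $a\in\R^k$ with $|a|\le q$, such that $F(x,0)=u(x)$ and
\begin{equation}\label{split}
\Bigl|\,d\bigl(F(x,a),F(y,a')\bigr)^2-|\Phi(x)+a-\Phi(y)-a'|^2-\rho(x,y)^2\Bigr|\le\frac1q .
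\end{equation}
\end{Def}

Every map has a $(0,q)$-splitting. The existence of a splitting persists if we shrink $P$ or decrease $q$. It also persists if we decrease $k$, since a coordinate of $\Phi$ can be absorbed into $\rho$. The next lemma says that pushing towards a distant point, transversally to the flats, increases $k$.

\begin{Lem}\label{gain}
Given $r\ge1$ and $\eps,\Lambda>0$, there is $t_0$ such that for every finite $P\subset G$ and every $k$ the following holds for some $D\ge t_0$. Let $u$ be a $\Lambda$-Lipschitz map from $P$ to a CAT(0) space, with a $(k,D)$-splitting. Let $p$ be a point with
\begin{equation}\label{far}
d(p,u(x))\ge D,\qquad|d(p,F(x,a))-d(p,u(x))|\le1/D\qquad(x\in P,\ |a|\le D).
\end{equation}
Let $u_t(x)$ be obtained by moving $u(x)$ a distance $t$ towards $p$. Then there is $t\in[0,t_0]$ such that $u_t$ has a $(k+1,r^2)$-splitting on $xB_r$, for all but at most $\eps|P|$ of the points $x$ with $xB_r\subset P$.
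\end{Lem}

\begin{proof}
Put $W=\Lambda r+r^2$ and $M=(2\Lambda r|B_r|)^2$. Choose an integer $N\ge2r^2M/\eps$, and let $t_0=2NW$. Suppose that for some $P$ and $k$ there are counterexamples with $D\to\infty$. Take their ultralimit $Z$, based at the image of a point of $P$.

The splittings converge to parallel $k$-flats through the points $u(x)$. We write their parallel set as $\R^k\times Z'$, in such a way that $F(x,a)=(\Phi(x)+a,z_x)$. The points $p$ give a Busemann flow $(b,R)$. By \eqref{far}, the function $b$ takes a constant value $-s_x$ on $\R^k\times\{z_x\}$. Lemma \ref{flats} then shows that
\[
R_t(a,z_x)=(a,\gamma_x(s_x+t))\qquad(a\in\R^k,\ t\ge0)
\]
for a ray $\gamma_x:[s_x,\infty)\to Z'$. We apply Lemma \ref{rays} to the trajectories $(0,\gamma_x)$.

Suppose $xB_r\subset P$. For $y\in xB_r$ we have $|s_y-s_x|\le\Lambda r$, so
\[
e_x(s)=\sum_{y,y'\in xB_r}d(\gamma_y(s),\gamma_{y'}(s))^2
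\]
is defined and nonincreasing for $s\ge s_x+W$. If $s_y\le s_{y'}$, then \eqref{bus} gives $d(\gamma_y(s_{y'}),z_{y'})\le d(z_y,z_{y'})\le2\Lambda r$. Hence $e_x\le M$.

Call $j\in\{1,\dots,N\}$ \emph{bad} for $x$ if $e_x$ drops by more than $1/(2r^2)$ on the interval
\[
I_{x,j}=[s_x+(2j-1)W,\ s_x+(2j+1)W].
\]
At most $2r^2M\le\eps N$ values are bad for a given $x$. So some $j$ is bad for at most $\eps|P|$ points. Put $t=2jW$, and let $x$ be a point for which $j$ is not bad. For $y,y'\in xB_r$ and $(a,\tau)\in\R^k\times\R$ of norm at most $r^2$, define
\begin{gather*}
\Phi'(y)=(\Phi(y),s_y),\qquad\rho'(y,y')=d\bigl(\gamma_y(s_x+t),\gamma_{y'}(s_x+t)\bigr),\\
F'(y,(a,\tau))=\bigl(\Phi(y)+a,\ \gamma_y(s_y+t+\tau)\bigr).
\end{gather*}
Then $F'(y,0)=R_tu(y)$. All the parameters at which the rays are evaluated lie in $I_{x,j}$. By Lemma \ref{rays}, these data satisfy \eqref{split} with error at most $1/(2r^2)$.

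Choose a fine finite net, containing $0$, in the ball of radius $r^2$ in $\R^{k+1}$. Represent the finitely many corresponding points $F'(y,\cdot)$ by sequences, using $u_t(y)$ for $F'(y,0)$, and assign to any other vector the point of a nearest element of the net. For almost every index with respect to the ultrafilter, this gives a $(k+1,r^2)$-splitting of $u_t$ on $xB_r$. There are only finitely many $x$, so we have contradicted the choice of the counterexamples.
\end{proof}

\subsection{Construction of the flat limit}
Let $X$ be a CAT(0) space of rank at most $n$, and let $f:G\to X$ be $L$-Lipschitz. Let $\Omega$ be the set of pairs $\omega=(\Phi,\rho)$, where $\Phi:G\to\R^n$ vanishes at $1$, $\rho$ is a pseudometric on $G$, and
\[
\sigma(g,h):=\bigl(|\Phi(g)-\Phi(h)|^2+\rho(g,h)^2\bigr)^{1/2}\le(L+1)|g^{-1}h| .
\]
Under pointwise convergence $\Omega$ is compact and metrizable. The group acts on it on the right, by
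\[
\omega x=\bigl(\Phi(x\,\cdot)-\Phi(x),\ \rho(x\,\cdot,x\,\cdot)\bigr).
\]
Our goal is the following.

\begin{Thm}\label{flat}
There are $(L+1)$-Lipschitz maps $u_i:G\to X$, each at bounded distance from $f$, and a $G$-invariant Borel probability measure $\nu$ on $\Omega$, with these properties.
\begin{enumerate}
\item For every $r$, the law of $x\mapsto\bigl(d(u_i(xg),u_i(xh))\bigr)_{g,h\in B_r}$ converges to the law of $(\sigma(g,h))_{g,h\in B_r}$ under $\nu$.
\item For every $g$, the limit $\lambda(g)=\lim_i\ell_{u_i}(g)$ exists and is at most $\ell_f(g)$.
\item The pseudometric $\rho$ is bounded for $\nu$-almost every $\omega$.
\end{enumerate}
\end{Thm}

\begin{proof}
\emph{Step 1: a maximization problem.} Let $k_r(u,x)$ be the supremum of those $k$ for which $u$ has a $(k,r^2)$-splitting on $xB_r$. There is $r_0$ such that $k_r\le n$ for all $r\ge r_0$, since otherwise an ultralimit of $X$ would contain $\R^{n+1}$.

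For $\Lambda\ge L$, let $\mathcal A(\Lambda,r)$ be the set of $\Lambda$-Lipschitz maps $u$ at bounded distance from $f$ which satisfy
\[
\ell_u(g)^2\le\ell_f(g)^2+1/r\qquad(g\in B_r).
\]
This set contains $f$. Put
\[
K(\Lambda)=\inf_{r\ge r_0}\ \sup_{u\in\mathcal A(\Lambda,r)}m_x\,k_r(u,x).
\]
The function $K$ is nondecreasing. We fix a point $\Lambda\in(L,L+1)$ at which it is continuous.

\emph{Step 2: the limit.} For each $i$ choose an $(i,1/i)$-tiling $\mathcal T_i$, and a number $r_i\ge r_0$ which exceeds $i+\diam T$ for all its tiles $T$. Choose $u_i\in\mathcal A(\Lambda,r_i)$ with $m_xk_{r_i}(u_i,x)\ge K(\Lambda)-1/i$.

For a tile $T$, let $k_T$ be the maximum of $k_{r_i}(u_i,\cdot)$ on $T$. Then $u_i$ has a $(k_T,r_i^2)$-splitting $(\Phi_T,\rho_T,F_T)$ on $TB_i$. For $x\in T$ put $\kappa_i(x)=k_T$, so that
\begin{equation}\label{kappa}
m(\kappa_i)\ge K(\Lambda)-1/i .
\end{equation}
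Regard $\R^{k_T}$ as a subspace of $\R^n$, and for $x\in T$ define
\[
\omega_i(x)=\bigl(\Phi_T(x\,\cdot)-\Phi_T(x),\ \rho_T(x\,\cdot,x\,\cdot)\bigr)
\]
for arguments in $B_i$, extended by zero for other arguments. By \eqref{split}, each coordinate of $\omega_i(x)$ is bounded independently of $i$ and $x$. So the maps $\omega_i$ take values in a fixed compact product of intervals. After passing to a subsequence, their laws converge to a measure $\nu$.

Inequality \eqref{split} with $a=a'=0$ shows that $\nu$ is carried by $\Omega$ and that (1) holds. Fix $g\in G$ and finitely many coordinates. For large $i$, these coordinates of $\omega_i(xg)$ and of $\omega_i(x)g$ agree whenever $x$ and $xg$ lie in the same tile, and this fails on a set of mean at most $1/i$. Hence $\nu$ is invariant. Property (2) follows from (1) and the definition of $\mathcal A(\Lambda,r_i)$.

\emph{Step 3: $\rho$ is bounded.} Suppose that $\rho$ is unbounded with probability $\beta>0$. We show that $K(\Lambda+2\eta)\ge K(\Lambda)+\beta$ for every $\eta>0$, which contradicts the choice of $\Lambda$.

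Fix $\eta>0$, $r\ge r_0$ and a small $\eps>0$. We make the following choices, in this order.
\begin{itemize}
\item Let $t_0$ be given by Lemma \ref{gain} for $r,\eps,\Lambda$.
\item Let $\mathcal P$ be an $(r+t_0/\eta,\eps)$-tiling, with tiles of diameter at most $\Delta$.
\item Let $D$ be valid in Lemma \ref{gain} for all tiles of $\mathcal P$ and all $k\le n$. This is possible because there are finitely many tiles up to translation.
\item Let $D'$ be large in terms of $D,\Delta,\Lambda$.
\item Let $r'$ be so large that the open condition ``$\rho(1,g)>D'$ for some $g\in B_{r'}$'' has $\nu$-probability greater than $\beta-\eps$.
\item Let $i$ be large in terms of all the above.
\end{itemize}
By \eqref{port}, the set $A$ of those $x$ for which $\omega_i(x)$ satisfies the open condition has $m(A)>\beta-\eps$. Call a tile of $\mathcal P$ \emph{regular} if it lies inside a tile of $\mathcal T_i$, and \emph{active} if it is regular and meets $A$. For $i\ge\Delta$ the union of the irregular tiles has mean at most $1/i\le\eps$. So the union of the active tiles has mean at least $\beta-2\eps$.

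Let $P$ be active, with $P\subset T\in\mathcal T_i$. Choose $x\in P$ and $g\in B_{r'}$ with $\rho_T(x,xg)>D'$, and put
\[
p=F_T\bigl(xg,\ \Phi_T(x)-\Phi_T(xg)\bigr).
\]
This point is defined because $i$ is large. For $y\in P$ and $|a|\le D$, inequality \eqref{split} gives
\[
\bigl|d(p,F_T(y,a))^2-\rho_T(xg,y)^2\bigr|\le(D+\Lambda\Delta+1)^2+1,
\]
while $\rho_T(xg,y)\ge D'-\Lambda\Delta-1$. Our choice of $D'$ therefore ensures \eqref{far} for $u_i$ on $P$. Let $t_P\le t_0$ be the time provided by Lemma \ref{gain}.

Define $u:G\to X$ as follows. Outside the active tiles, $u=u_i$. For $y$ in an active tile $P$, obtain $u(y)$ by moving $u_i(y)$ towards the corresponding point $p$ by the distance
\[
\min\{t_P,\ \eta\operatorname{dist}(y,G\setminus P)\}.
\]
The map $u$ is at bounded distance from $f$. Adjacent points of one tile have images at most $\Lambda+\eta$ apart. Adjacent points of different tiles are each moved by at most $\eta$. So $u$ is $(\Lambda+2\eta)$-Lipschitz.

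Call $x$ \emph{deep} if $xB_{r+t_0/\eta}$ lies in one tile of $\mathcal P$. The remaining points have mean at most $\eps$. If $x$ is deep, all points of $u_i(xB_r)$ are moved by the same amount towards the same point, so their mutual distances do not increase. Hence
\[
\ell_u(g)^2\le\ell_f(g)^2+1/r_i+\eps(\Lambda+2\eta)^2r^2\qquad(g\in B_r),
\]
and $u\in\mathcal A(\Lambda+2\eta,r)$ if $\eps$ is small and $i$ is large.

At deep points of regular inactive tiles we have $k_r(u,x)\ge\kappa_i(x)$. At deep points of active tiles we have $k_r(u,x)\ge\kappa_i(x)+1$, outside a set of mean at most $\eps$. The points not covered by these two statements have mean at most $3\eps$. With \eqref{kappa} this gives
\[
m_xk_r(u,x)\ge K(\Lambda)-1/i+\beta-2\eps-3(n+1)\eps .
\]
Since $\eps$ is arbitrarily small, $i$ is arbitrarily large and $r\ge r_0$ is arbitrary, we conclude that $K(\Lambda+2\eta)\ge K(\Lambda)+\beta$.
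\end{proof}

From now on we write $\Phi_\omega$ for the first component of $\omega$, and we regard $\Phi(g):\omega\mapsto\Phi_\omega(g)$ as a vector in $H=L^2(\Omega,\nu;\R^n)$. Then $\Phi$ is a cocycle for the representation $(\pi(g)\psi)(\omega)=\psi(\omega g)$. By (1), $\lambda(g)^2=\|\Phi(g)\|^2+\int\rho(1,g)^2\,d\nu$. Since $\rho(1,g)/|g|\le\min\{L+1,\sup\rho/|g|\}$, properties (2) and (3) and dominated convergence give
\begin{equation}\label{lambda}
\|\Phi(g)\|\le\lambda(g)\le\ell_f(g),\qquad\lambda(g)=\|\Phi(g)\|+o(|g|).
\end{equation}

\section{From the flat limit to a homomorphism}\label{seccocycle}

We keep the notation of Section \ref{secflat}, and assume in addition that $f$ satisfies \eqref{qi}. The aim of this section is to prove the following.

\begin{Pro}\label{hom}
If $G$ has subexponential growth, there are a subgroup $\Gamma$ of finite index and a homomorphism $\chi$ from $\Gamma$ to a finite dimensional Euclidean space such that
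\[
|\chi(g)|\le\lambda(g)=|\chi(g)|+o(|g|)\qquad(g\in\Gamma).
\]
\end{Pro}

The lower bound in \eqref{qi} need not pass to $\Phi$ directly. It does pass to $\Phi$ along stationary paths.

\begin{Lem}\label{stationary}
Let $w_N=s_1\cdots s_N$ for a stationary sequence in a finite subset of $G$. Then
\[
c\lim_N\frac{\mathbb E|w_N|}N\le\liminf_N\frac{\mathbb E\|\Phi(w_N)\|}N .
\]
\end{Lem}

\begin{proof}
Computed at the point $f$, the speed \eqref{speed} in $Y_f$ is at least the left side. Computed at $u_i$, it is at most $\mathbb E\,\ell_{u_i}(w_N)/N$ for all $i$ and $N$. Let $i\to\infty$, then let $N\to\infty$ and use \eqref{lambda}.
\end{proof}

Decompose the real Hilbert space $L^2(\nu)$ as $H_{\rm c}\oplus H_{\rm w}$, where $H_{\rm c}$ is the closed span of the finite dimensional invariant subspaces. An invariant vector in $H_{\rm w}\otimes L^2(\nu)$ is a Hilbert--Schmidt intertwining operator, and a nonzero one would produce a finite dimensional invariant subspace of $H_{\rm w}$. So the invariant functions on $\Omega\times\Omega$ are orthogonal to $H_{\rm w}\otimes L^2(\nu)$. Decomposing each coordinate, we write $\Phi=\Phi^{\rm c}+\Phi^{\rm w}$. The next lemma does not require subexponential growth.

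\begin{Lem}\label{wm}
We have $\|\Phi^{\rm w}(g)\|=o(|g|)$.
\end{Lem}

\begin{proof}
Let $\phi$ be one coordinate of $\Phi$. Consider the Hilbert space of functions $\theta(\omega,s)$ on $\Omega\times S$ which satisfy
\[
\theta(\cdot,s)\in H_{\rm w},\qquad\theta(\omega s,s^{-1})=-\theta(\omega,s).
\]
It contains the restriction of $\phi^{\rm w}$ to $S$, and the coboundaries $\psi(\omega s)-\psi(\omega)$ with $\psi\in H_{\rm w}$. Let $\theta$ be the component of $\phi^{\rm w}$ orthogonal to the coboundaries. If $\theta=0$, then for each $\eps>0$ the cocycle $\phi^{\rm w}$ is the sum of a bounded cocycle and a cocycle of norm at most $\eps$ on $S$. In that case $\|\phi^{\rm w}(g)\|=o(|g|)$, as required.

Suppose then that $\theta\ne0$. Its definition gives
\begin{equation}\label{harm}
\sum_{s\in S}\theta(\omega,s)=0\ \text{ a.e.},\qquad\sum_{s\in S}\int\theta(\omega,s)\phi_\omega(s)\,d\nu=\|\theta\|^2 .
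\end{equation}
Put
\[
q(\omega,s)=1+|\theta(\omega,s)|+\theta(\omega,s),\qquad Q(\omega)=\sum_sq(\omega,s),\qquad\bar Q=\int Q\,d\nu .
\]
Consider the Markov chain on $\Omega\times\Omega$ which, from $(\omega,\omega')$, chooses $s$ with probability $q(\omega,s)/Q(\omega)>0$ and moves to $(\omega s,\omega's)$. By \eqref{harm},
\[
\sum_sq(\omega s,s^{-1})=Q(\omega)-2\sum_s\theta(\omega,s)=Q(\omega).
\]
Hence the measure $\bar Q^{-1}Q(\omega)\,d\nu(\omega)\,d\nu(\omega')$ is stationary. Start the chain at a point $(\omega,\omega')$ with this law, and let $s_1,s_2,\dots$ be the chosen generators. They form a stationary sequence which is independent of $\omega'$.

The reversal $(\omega,s)\mapsto(\omega s,s^{-1})$ preserves the measure on $\Omega\times S$ and the weight $1+|\theta|$, and it changes the sign of $\phi_\omega(s)$. Therefore
\[
\mathbb E\,\phi_\omega(w_N)=N\,\mathbb E\,\phi_\omega(s_1)=N\|\theta\|^2/\bar Q .
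\]
Since $|\phi_\omega(g)|\le(L+1)|g|$ for every $\omega$, it follows that $\lim\mathbb E|w_N|/N>0$.

On the other hand, $\Phi_{\omega'}(w_N)$ is a Birkhoff sum of the bounded function $\Phi_{\omega'}(s_1)$. So $\Phi_{\omega'}(w_N)/N$ converges almost surely to the conditional expectation $U$ of that function on the shift invariant events. For a stationary Markov chain, a shift invariant random variable is almost surely a function of the initial state. Thus $U=U(\omega,\omega')$. This function is $G$-invariant, because every generator is chosen with positive probability. The same reversal, now applied to both coordinates, gives
\[
\mathbb E|U|^2=\mathbb E\langle U,\Phi_{\omega'}(s_1)\rangle=\frac1{\bar Q}\sum_s\iint\theta(\omega,s)\,\langle U(\omega,\omega'),\Phi_{\omega'}(s)\rangle\,d\nu\,d\nu .
\]
The right side vanishes, since the coordinates of $U$ are orthogonal to $H_{\rm w}\otimes L^2(\nu)$. By independence and bounded convergence,
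\[
\mathbb E\|\Phi(w_N)\|^2=\mathbb E|\Phi_{\omega'}(w_N)|^2=o(N^2).
\]
This contradicts Lemma \ref{stationary}.
\end{proof}

For a finite dimensional invariant subspace $V\subset H$, let $\Phi^V$ be the projection of $\Phi$ to $V$. Given $\eps>0$, we can choose $V$ so that $\|\Phi^{\rm c}(s)-\Phi^V(s)\|\le\eps$ for $s\in S$. By Lemma \ref{wm},
\begin{equation}\label{large}
\|\Phi(g)-\Phi^V(g)\|\le\eps|g|+o(|g|).
\end{equation}

\begin{proof}[Proof of Proposition \ref{hom}]
Choose $V_0$ satisfying \eqref{large} with $\eps=c/2$, and let $\Gamma=G_{V_0}$ be the subgroup which Lemma \ref{fd} provides for $\Phi^{V_0}$. Then $\Phi^{V_0}$ is bounded on $[\Gamma,\Gamma]$. Write $|g|_\infty=\lim|g^N|/N$. For $g\in[\Gamma,\Gamma]$, Lemma \ref{stationary} applied to the constant sequence $g$ gives $c|g|_\infty\le\frac c2|g|_\infty$. Thus
\begin{equation}\label{stable}
|g|_\infty=0\qquad(g\in[\Gamma,\Gamma]).
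\end{equation}

Let $\Pi$ be the orthogonal projection of $H$ onto $H^\Gamma$, and put $\chi=\Pi\Phi$ on $\Gamma$. This is a homomorphism. Its image spans a finite dimensional space, because $\Gamma$ is finitely generated, and $|\chi|\le\|\Phi\|\le\lambda$. By \eqref{lambda}, it remains to show that $\|(1-\Pi)\Phi(g)\|=o(|g|)$ on $\Gamma$. By \eqref{large}, it is enough to show that $(1-\Pi)\Phi^V$ is bounded on $\Gamma$ for every finite dimensional invariant subspace $V$.

Choose a normal subgroup $G'$ of finite index in $G$ which is contained in $\Gamma\cap G_V$. Let $\chi'$ be the projection of $\Phi^V$ to $V^{G'}$, which is a homomorphism on $G'$. Take $g\in G'$ and $h\in\Gamma$. The commutator $hgh^{-1}g^{-1}$ lies in $G'\cap[\Gamma,\Gamma]$. Since $\chi'$ is Lipschitz, \eqref{stable} shows that $\chi'(hgh^{-1})=\chi'(g)$. On the other hand, projecting the identity
\[
\Phi(hgh^{-1})=\Phi(h)+\pi(h)\Phi(g)-\pi(hgh^{-1})\Phi(h)
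\]
to $V^{G'}$ gives $\chi'(hgh^{-1})=\pi(h)\chi'(g)$. So $\chi'(g)$ is $\Gamma$-invariant, and $\chi'=\Pi\Phi^V$ on $G'$. By Lemma \ref{fd}, the cocycle $(1-\Pi)\Phi^V$ of $\Gamma$ is bounded on $G'$. As $G'$ has finite index, it is bounded on $\Gamma$.
\end{proof}

\section{Actions of groups of subexponential growth}\label{secaction}

This section is independent of the previous two, and makes no assumption on the rank.

\begin{Thm}\label{action}
Let a finitely generated group $\Gamma$ of subexponential growth act by isometries on a CAT(0) space $Y$. Let $\chi$ be a homomorphism from $\Gamma$ to a finite dimensional Euclidean space $E$. Suppose that
\begin{enumerate}
\item $\ell_y(g)\ge|\chi(g)|$ for all $y\in Y$ and $g\in\Gamma$;
\item there are points $y_i\in Y$ for which $\ell_{y_i}$ converges pointwise to a function $\lambda$ with $\lambda(g)=|\chi(g)|+o(|g|)$.
\end{enumerate}
Then $\ell_y(g)=|\chi(g)|+o(|g|)$ for every $y\in Y$.
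\end{Thm}

The growth hypothesis is needed. The usual action of the lamplighter group on a tree satisfies (1) and (2), with $y_i$ tending to the fixed end, and it violates the conclusion.

We may assume that $\chi(\Gamma)$ spans $E$. Replacing $Y$ by the closed convex hull of the orbits of the $y_i$, we may also assume that $Y$ is separable. In this section, word length and balls refer to a finite symmetric generating set of $\Gamma$. We prove the theorem through two lemmas.

\begin{Lem}\label{fixed}
For each unit vector $v\in E$ there is a $\Gamma$-fixed point $\xi_v\in\partial Y$. The associated Busemann flows $(b_v,R^v)$ can be taken to satisfy, for all $y\in Y$, $g\in\Gamma$ and unit vectors $v,v'$,
\begin{align}
b_v(gy)&=b_v(y)-\langle v,\chi(g)\rangle,\label{char}\\
\lim_{t\to\infty}b_{v'}(R^v_ty)/t&=-\langle v,v'\rangle.\label{slope}
\end{align}
\end{Lem}

\begin{proof}
The image of the generating set under $\chi$ is symmetric and spans $E$. So a small perturbation $\mu$ of the uniform measure on the generators has the same support and satisfies $\sum_s\mu(s)\chi(s)=\alpha v$ for some $\alpha>0$. Let $w_N$ be the random walk with step law $\mu$. Almost surely $\chi(w_N)=\alpha Nv+o(N)$.

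By (1), the speed of this walk in $Y$ is at least $\alpha$. By \eqref{speed} at the points $y_i$, the speed is at most $\mathbb E\lambda(w_N)/N$ for every $N$, and this tends to $\alpha$ by (2). So the speed is $\alpha$. Theorem \ref{km} gives a random ray $\gamma$ with
\begin{equation}\label{track}
d(w_Ny,\gamma(\alpha N))=o(N).
\end{equation}
Its endpoint satisfies $\xi(s_1,s_2,\dots)=s_1\xi(s_2,s_3,\dots)$.

Let $\psi$ be a bounded Borel function on $\partial Y$. The function $g\mapsto\mathbb E\psi(g\xi)$ is $\mu$-harmonic, so it is constant by Theorem \ref{avez}. Its value at $w_N$ is $\mathbb E[\psi(\xi)\mid s_1,\dots,s_N]$. By martingale convergence, $\psi(\xi)$ is almost surely constant. Since $\partial Y$ is separable and metrizable, $\xi$ is almost surely equal to a single point $\xi_v$. Every generator fixes this point.

It follows that $\beta(g)=b_v(y)-b_v(gy)$ is a homomorphism which does not depend on $y$. Taking $y=y_i$ gives $|\beta|\le\lambda$, and passing to powers gives $|\beta|\le|\chi|$. By homogeneity and continuity this inequality extends to $(\Gamma/[\Gamma,\Gamma])\otimes\R$. Hence $\beta=\langle v_1,\chi\rangle$ for a vector $v_1$ with $|v_1|\le1$. By \eqref{track}, $\beta(w_N)=\alpha N+o(N)$. So $\langle v_1,v\rangle=1$, which forces $v_1=v$. This proves \eqref{char}.

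Finally, \eqref{track} and \eqref{char} give $b_{v'}(\gamma(\alpha N))=-\alpha N\langle v,v'\rangle+o(N)$, which is \eqref{slope}.
\end{proof}

Given $y\in Y$, define $z:E\to Y$ by $z(tv)=R^v_ty$ for $t\ge0$ and $|v|=1$. Put
\[
e(g)=\bigl(\ell_y(g)^2-|\chi(g)|^2\bigr)^{1/2}.
\]
The next lemma says that, on average, $g$ acts on the image of $z$ as translation by $\chi(g)$, with error $e(g)$.

\begin{Lem}\label{translate}
For each $g\in\Gamma$ there is a continuous function $\delta_g\ge0$ on $E$, whose average over the ball $\{|w|\le T\}$ tends to $0$ as $T\to\infty$, such that
\[
d\bigl(gz(w),\,z(w+\chi(g))\bigr)\le e(g)+\delta_g(w)\qquad(w\in E).
\]
\end{Lem}

\begin{proof}
The maps $R^v_t$ are $1$-Lipschitz and commute with $\Gamma$, so $\ell_{z(w)}\le\ell_y$. If $\chi(g)=0$ we may therefore take $\delta_g=0$.

We next check that $z$ is $1$-Lipschitz. Convexity and \eqref{slope} give $b_{v'}(z(tv))\le b_{v'}(y)-t\langle v,v'\rangle$. By \eqref{bus},
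\[
d\bigl(z(t'v'),z(tv)\bigr)^2\le t^2+t'^2-2tt'\langle v,v'\rangle=|tv-t'v'|^2 .
\]

Now let $\chi(g)=a=tv$, with $t>0$ and $|v|=1$. By \eqref{bus} and \eqref{char},
\[
d\bigl(R^v_tz(w),gz(w)\bigr)^2\le\ell_y(g)^2+t^2-2t^2=e(g)^2 .
\]
Put $\psi(w)=b_v(z(w))+\langle v,w\rangle$. Since $d(z(w),z(w+a))\le t$, another application of \eqref{bus} gives
\[
d\bigl(R^v_tz(w),z(w+a)\bigr)^2\le2t\bigl(\psi(w+a)-\psi(w)\bigr).
\]
Let $\delta_g(w)$ be the square root of the right side. The asserted inequality follows.

The function $\psi$ is Lipschitz, and by \eqref{slope} it is sublinear along every ray from the origin. As the unit sphere of $E$ is compact, $\psi(w)=o(|w|)$. In the integral of $\psi(w+a)-\psi(w)$ over $\{|w|\le T\}$, everything cancels except for an integral of $\pm\psi$ over a set of volume $O(T^{\dim E-1})$, on which $\psi=o(T)$. So the average of $\delta_g^2$ tends to $0$. By the Cauchy--Schwarz inequality, so does the average of $\delta_g$.
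\end{proof}

\begin{proof}[Proof of Theorem \ref{action}]
Fix $\eps>0$. By (2), there is an integer $r\ge1$ with $\lambda(g)^2-|\chi(g)|^2<\eps^2r^2$ for all $g\in B_r$. Take $y=y_i$, with $i$ so large that $e(g)\le\eps r$ on $B_r$.

Write an arbitrary $g\in\Gamma$ as $g_1\cdots g_N$, with $g_j\in B_r$ and $N=\lceil|g|/r\rceil$. Put $a_j=\chi(g_{j+1}\cdots g_N)$. For $w\in E$, the points
\[
g_1\cdots g_j\,z(w+a_j),\qquad0\le j\le N,
\]
lead from $z(w+\chi(g))$ to $gz(w)$. Since $a_{j-1}=a_j+\chi(g_j)$, Lemma \ref{translate} bounds the $j$th step by $\eps r+\delta_{g_j}(w+a_j)$. The first point is within $|\chi(g)|+|w|$ of $y$, and the last is within $|w|$ of $gy$. Hence
\[
\ell_y(g)\le|\chi(g)|+2|w|+\eps rN+\sum_{j=1}^N\delta_{g_j}(w+a_j).
\]
Average this over the ball $\{|w|\le\eps N\}$. (If $E=0$, the sum vanishes and no averaging is needed.) The points $w+a_j$ lie in a ball of radius $C_1N$ about the origin, with $C_1$ independent of $g$. So the average of the $j$th term is at most $(C_1/\eps)^{\dim E}$ times the average of $\delta_{g_j}$ over that ball. Since $B_r$ is finite, this tends to $0$ as $N\to\infty$, uniformly in $j$. We obtain
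\[
\ell_y(g)\le|\chi(g)|+3\eps|g|+o(|g|).
\]
This estimate is unaffected by a change of $y$, and $\eps$ is arbitrary. Together with (1), it proves the theorem.
\end{proof}

\section{Applications}\label{end}

Finite groups satisfy Theorems \ref{A} and \ref{B} trivially, so we continue to assume that $G$ is infinite.

\begin{proof}[Proof of Theorem \ref{A}]
Let $G$ have subexponential growth, let $X$ have finite rank, and let $f:G\to X$ satisfy \eqref{qi}. Take $\Gamma$ and $\chi$ from Proposition \ref{hom}, and consider the action of $\Gamma$ on $Y_f$. The word length of $\Gamma$ is comparable to that of $G$. Hypothesis (2) of Theorem \ref{action} holds with $y_i=u_i$. Since $\ell_f\ge\lambda\ge|\chi|$, every $y\in Y_f$ satisfies
\[
\ell_y(g)\ge\lim_N\ell_y(g^N)/N=\lim_N\ell_f(g^N)/N\ge|\chi(g)|,
\]
which is hypothesis (1). The theorem gives
\[
c|g|-C\le\ell_f(g)=|\chi(g)|+o(|g|)\qquad(g\in\Gamma).
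\]
Hence $\chi$ has finite kernel. So $\Gamma$ is finitely generated with finite commutator subgroup. Each generator then has a centralizer of finite index, and the centre of $\Gamma$ has finite index in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that $\Phi^V$ is bounded for every finite dimensional invariant subspace $V$. Then $\lambda(g)=o(|g|)$ by \eqref{large} and \eqref{lambda}. So there are $r$ and $i$ with $\ell_{u_i}\le cr/2$ on $B_r$, and therefore $\ell_{u_i}(g)\le c(|g|+r)/2$ for all $g$. As $\ell_{u_i}-\ell_f$ is bounded and $G$ is infinite, this contradicts $\ell_f(g)\ge c|g|-C$.

Thus $G$ has infinite image in $\Isom(V)$ for some $V$. This image is finitely generated, linear and amenable, so it is virtually solvable \cite{Ti}. An infinite finitely generated virtually solvable group has a subgroup of finite index which surjects onto $\Z$.
\end{proof}

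For Theorem \ref{B} we must show that the maps $u_i$ do not collapse volume. This follows from a degree argument. The use of compactly supported cohomology here is modelled on the work of Geoghegan and Ontaneda \cite{GO} on cocompact CAT(0) spaces.

\begin{Lem}\label{onto}
Suppose there is a quasi-isometry $f$ from $G$ to a CAT(0) space $X$. For every $\Lambda$ there is $R$ such that every $\Lambda$-Lipschitz map $P:G\to G$ of bounded displacement satisfies $P(G)B_R=G$.
\end{Lem}

\begin{proof}
Cover $X$ by open balls of a fixed radius centred at the points $f(g)$. Let $\mathcal K$ be the nerve, with vertex set $G$. Its simplices have uniformly bounded diameter in $G$, so it is locally finite and finite dimensional. We use coefficients in $\Z/2$.

The trace of the cover on an open ball of $X$ is a finite cover of a convex set by open convex sets. Its nerve is therefore a contractible subcomplex of $\mathcal K$. It follows that $\mathcal K$ is uniformly acyclic: for each $r$ there is $r'$ such that every reduced cycle with vertices in a ball $xB_r$ bounds a chain with vertices in $xB_{r'}$.

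Say that a chain map or chain homotopy on $\mathcal K$ \emph{follows} a map $\phi:G\to G$ if it sends each simplex to a chain supported within a uniformly bounded distance of the $\phi$-images of its vertices. Chain maps are required to preserve the augmentation. Uniform acyclicity and induction on dimension give two facts.
\begin{itemize}
\item Every Lipschitz map is followed by a chain map, with a bound depending only on its Lipschitz constant.
\item Two chain maps following the same Lipschitz map are joined by a chain homotopy which follows it, with a bound depending only on their bounds and on the Lipschitz constant.
\end{itemize}
If $\phi$ is finite-to-one, these operators act on finitely supported cochains. So $\phi$ induces a map on their cohomology $H_c^*(\mathcal K)$. This map is functorial, and it is unchanged by bounded perturbations of $\phi$.

We claim that $H_c^*(\mathcal K)\ne0$. Suppose otherwise. We first show that every cocycle $\zeta$ supported in a ball $xB_r$ is the coboundary of a cochain supported in $xB_{r'}$, where $r'$ depends only on $r$. Let $\tau_x$ be a chain map following left translation by $x$. The cocycle $\tau_x^*\zeta$ is supported in a ball about $1$ whose radius depends only on $r$. There are finitely many such cocycles, so $\tau_x^*\zeta=\delta\zeta'$, with $\zeta'$ supported in another such ball. If $h$ is a chain homotopy as above from $\tau_x\tau_{x^{-1}}$ to the identity, then $\zeta=\delta(\tau_{x^{-1}}^*\zeta'+h^*\zeta)$, as required.

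Now we construct an operator $J$ of degree $-1$ on finitely supported cochains, which moves supports a bounded distance and satisfies $\delta J+J\delta=1$. We use downward induction on the degree, starting above $\dim\mathcal K$. If $e$ is the indicator cochain of a simplex, then $e+J\delta e$ is a cocycle supported near that simplex. We let $Je$ be a primitive of it, again supported near the simplex. In degree $0$ the cocycle vanishes, so $e=J\delta e$ for every vertex. Since $J$ moves supports a bounded distance, it extends to all cochains, and we may sum this identity over the vertices. For the constant cochain this gives $\mathbf 1=J\delta\mathbf 1=0$, a contradiction. The claim follows.

Fix a finitely supported cocycle $\zeta$ with nonzero class, and let $g\in G$. The map $x\mapsto g^{-1}P(x)$ is $\Lambda$-Lipschitz and at bounded distance from a left translation. It therefore induces an automorphism of $H_c^*(\mathcal K)$, and the pullback of $\zeta$ is nonzero. Computing this pullback with a chain map whose bound depends only on $\Lambda$, we find $x$ with $|g^{-1}P(x)|\le R$, where $R$ depends only on $\Lambda$ and $\zeta$.
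\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $f:G\to X$ be a quasi-isometry, with quasi-inverse $\bar f$. For a large fixed $D_0$, the $D_0$-separated subsets of balls of radius $2D_0$ in $X$ have bounded cardinality. A $k$-flat in an ultralimit of $X$ produces such a subset with $k$ points. So $X$ has rank at most $n$ for some $n$, and Theorem \ref{flat} applies.

The maps $P_i=\bar f\circ u_i$ have a common Lipschitz constant, and each has bounded displacement. By Lemma \ref{onto}, $m(P_i(G))\ge\beta:=1/|B_R|$, with $R$ independent of $i$. Choose a set $A_i$ which $P_i$ maps bijectively onto $P_i(G)$. Then $m(A_i)\ge\beta$, so for every $r$
\begin{equation}\label{volume}
m_x|P_i(xB_r)|\ge m_x|A_i\cap xB_r|=m(A_i)\,|B_r|\ge\beta|B_r| .
\end{equation}

By Theorem \ref{flat}(3), there is $D$ such that $\sup\rho\le D$ with probability greater than $1-\beta/2$. Fix $r\ge1$. When $\sup\rho\le D$, the ball $B_r$ is a union of at most $C_1r^n$ sets of $\sigma$-diameter less than $D+1$, where $C_1$ depends only on $n$ and $L$. This is an open condition on the matrix $(\sigma(g,h))_{g,h\in B_r}$. By Theorem \ref{flat}(1) and \eqref{port}, for large $i$ the set $u_i(xB_r)$ has such a cover for all $x$ outside a set of mean at most $\beta/2$.

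The image under $\bar f$ of a set of diameter less than $D+1$ has at most $C_2$ points, with $C_2$ independent of $r$. So \eqref{volume} gives
\[
\beta|B_r|\le C_1C_2r^n+\tfrac12\beta|B_r| .
\]
Thus $G$ has polynomial growth, and it is virtually abelian by Theorem \ref{A}.
\end{proof}

\end{document}
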